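\documentclass{amsart}
\usepackage[mathscr]{eucal}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}
\swapnumbers
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Conv}[equation]{Convention}
\newtheorem{Cons}[equation]{Construction}
\newtheorem{Rem}[equation]{Remark}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\SW}{\mathbb{SW}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cat}[1]{\mathscr{#1}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Fr}{\mathrm{Fr}}
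\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\cre}{cr}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{On conservativity and a Nullstellensatz for the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a commutative ring spectrum which admits any nonzero map of spectra to a $p$-complete sphere admits a ring map to the spherical Witt vectors of an algebraically closed field. It follows that every commutative ring spectrum which is conservative on $p$-local spectra splits off the sphere after $p$-completion. This determines the jointly conservative families of geometric functors out of the $\infty$-category of $p$-local spectra. The proof identifies a Frobenius perfection of an arbitrary commutative ring spectrum with the cohomology of its stack of points.
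\end{abstract}

\maketitle
\setcounter{section}{1}

\subsection*{Introduction}

A family of geometric functors out of a tensor triangulated (`tt') category plays the role of a cover, and the first thing to ask of a cover is that it see every nonzero object. Barthel, Castellana, Heard and Sanders showed that such a jointly conservative family is jointly surjective on Balmer spectra \cite[Theorem 1.4]{BCHS}. They also found out what surjectivity measures: a family hits every homological prime precisely when it sees every nonzero weak ring \cite[Theorem~1.9]{BCHS}. Conservativity itself escapes this description, already for the stable homotopy category. The Morava $K$-theories account for every prime and yet they all annihilate the Brown--Comenetz dual $I$ of the sphere; see \cite[Example~1.2]{BCHS} and \cite{BCHSZ}.

In algebra one recognizes covers by lifting geometric points, and the Nullstellensatz guarantees that there are enough of them. Burklund, Schlank and Yuan \cite{BSY} proved a Nullstellensatz at each finite chromatic height: every nonzero $T(n)$-local commutative ring spectrum maps to the Lubin--Tate theory of an algebraically closed field. Barthel, Hyslop and Ramzi \cite{BHR} have since built geometric points for all homological primes, at the price of relaxing commutativity. These results describe the points behind the homological spectrum, whereas $I$ has empty homological support.

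In this paper, we find the geometric points that govern conservativity over the sphere. They are the ring maps to spherical Witt vectors, and we prove that a commutative ring spectrum has such a point as soon as it does not annihilate $I$. No finiteness or connectivity is assumed. Thus a single nonzero stable cohomotopy class forces the existence of a map of $\mathbb E_\infty$-rings, and in particular a splitting of the $p$-completed unit. The latter is a direct summand theorem for the sphere spectrum.

As applications, we show that a jointly conservative family out of the $\infty$-category of $p$-local spectra always has a member which is faithful on finite spectra, that conservative commutative algebras over the $p$-local sphere are descendable, and that jointly conservative families of ring maps are jointly surjective on the new points.

\subsection*{Results and proofs}

We fix a prime $p$. A \emph{commutative ring spectrum} is an $\mathbb E_\infty$-algebra in the $\infty$-category $\Sp$ of spectra, and ring maps are $\mathbb E_\infty$-maps. We write $\bS_p$ for the $p$-complete sphere and $I$ for the $p$-primary Brown--Comenetz dual of the sphere, so that $IX=\hom(X,I)$ has $\pi_{-n}IX=\Hom(\pi_nX,\bQ_p/\bZ_p)$. Since $\hom(I,I)\simeq\bS_p$, we have
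\[
DX:=\hom(X,\bS_p)\simeq I(X\otimes I).
\]
In particular, $X\otimes I=0$ if and only if $DX=0$.

A \emph{perfect ring} is an ordinary $\Fp$-algebra $A$ with bijective Frobenius. Its spherical Witt vectors $\SW(A)$ form a connective $p$-complete commutative ring spectrum with $\pi_0\SW(A)=W(A)$ and $\SW(A)\otimes\Fp\simeq A$, and the functor $\SW$ is fully faithful; see \cite[Example 5.2.7]{Lurie} and \cite[Section 2]{BSY}. As $\SW(\Fp[t^{1/p^\infty}])$ is the completion of the monoid ring $\bS[t^{1/p^\infty}]$, each Teichm\"uller representative $[a]\in W(A)$ is the image of~$t$ under a ring map $\bS[t]\to\SW(A)$. The Teichm\"uller representatives of an $\Fp$-basis of~$A$ define a $p$-adic equivalence $\bigoplus\bS\to\SW(A)$. Hence $\SW(A)\otimes T\simeq\bigoplus T$ whenever the homotopy groups of $T$ are $p$-power torsion.

\begin{Def}
A \emph{spherical point} of a commutative ring spectrum $R$ is a ring map $R\to\SW(k)$, where $k$ is an algebraically closed field of characteristic $p$.
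\end{Def}

\begin{Exa}
Every augmented $\bS$-algebra has a spherical point. So does $\SW(\mathbb F_{p^2})$, although it has no ring map to $\bS_p$. On the other hand, $MU$ has none, since it annihilates the positive stable stems.
\end{Exa}

\begin{Conv}
A spectrum is \emph{$m$-connective} if $\pi_k=0$ for $k<m$, \emph{coconnective} if $\pi_k=0$ for $k>0$, and \emph{$p$-finite} if the sum of its homotopy groups is a finite $p$-group. All functors on perfect rings that we consider are accessible, so natural transformations between spectrum-valued ones form a small spectrum $\Nat(-,-)$.
\end{Conv}

\begin{Thm}\label{thm:main}
For a commutative ring spectrum $R$, the following are equivalent:
\begin{enumerate}
\item $R\otimes I\neq0$, that is, there is a nonzero map of spectra $R\to\Sigma^n\bS_p$ for some $n$;
\item the functor $R\otimes-$ is conservative on $p$-local spectra;
\item the unit $\bS_p\to R^\wedge_p$ has a retraction as a map of spectra;
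\item $R$ has a spherical point.
\end{enumerate}
\end{Thm}

\begin{Rem}\label{rem:En}
Full commutativity is essential. For each $n$, Burklund \cite{Burklund} has shown that $\bS/p^s$ is an $\mathbb E_n$-ring for large $s$. It satisfies (a) and none of the other conditions.
\end{Rem}

\begin{Rem}
The model for the implication from (a) to (c) is Hochster's proof of the direct summand theorem in characteristic $p$ \cite{Hochster}, which can be phrased in terms of the action of Frobenius on top local cohomology. Here $R\otimes I$ takes the place of local cohomology. A commutative ring spectrum has no Frobenius endomorphism, only the Tate-valued Frobenius $\Fr\colon R\to R^{tC_p}$ of \cite[Section IV.1]{NS}. However, the Segal conjecture turns this map into an endomorphism of $R\otimes I$:
\end{Rem}

\begin{Cons}
Let $\bar\rho$ be the reduced regular representation of $C_p$ and put $\Lambda_N=\Sigma(S^{-N\bar\rho})_{hC_p}$. For a spectrum $X$ with trivial action there is a natural equivalence $X^{tC_p}\simeq\lim_N X\otimes\Lambda_N$; see \cite[Theorem 16.1]{GM}. By the theorem of Lin and Gunawardena, $\can\colon\bS\to\bS^{tC_p}$ is a $p$-completion. The homotopy groups of $\Lambda_N$ are finitely generated, and the transition maps between them vanish after inverting $p$. So each tower $\{\pi_k\Lambda_N\}$ is pro-isomorphic to a tower of finite $p$-groups with limit $\pi_k\bS_p$, and therefore $\colim_N I\Lambda_N\to I$ is an equivalence. The evaluation pairings thus give a natural map
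\[
\lambda_X\colon X^{tC_p}\simeq\lim_N X\otimes\Lambda_N\longrightarrow\lim_N\hom(I\Lambda_N,X\otimes I)\simeq\hom(I,X\otimes I)
\]
such that $\lambda_X\circ\can$ is the unit of adjunction. For a commutative ring spectrum $R$, let
\[
\varphi_R\colon R\otimes I\to R\otimes I
\]
be adjoint to $\lambda_R\circ\Fr$. It is natural in $R$, and we set
\[
(R\otimes I)_\perf=\colim\big(R\otimes I\xrightarrow{\varphi_R}R\otimes I\xrightarrow{\varphi_R}\cdots\big).
\]
\end{Cons}

\begin{Lem}\label{lem:phi}
The maps $\varphi_R$ have the following properties.
\begin{enumerate}
\item $\varphi_\bS$ is the identity.
\item The dual endomorphism $\kappa=I\varphi_R$ of $DR$ sends a map $f\colon R\to\Sigma^n\bS_p$ to the composite $\can^{-1}\circ f^{tC_p}\circ\Fr$.
\item For a perfect ring $A$ and $a\in A$, we have $\varphi_{\SW(A)}\circ([a]\otimes I)\simeq[a^p]\otimes I$. In particular, $\varphi_{\SW(A)}$ is an equivalence.
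\end{enumerate}
\end{Lem}

\begin{proof}
Part (a) holds because $\Fr=\can$ on $\bS$. Part (b) follows from the naturality of~$\lambda$, as $\lambda_{\bS_p}$ is inverse to $\can$. On a suspension spectrum the Tate diagonal is induced by the diagonal of the space; see \cite[proof of Lemma IV.3.1]{NS}. Hence $\Fr(t)=\can(t^p)$ in $\bS[t]$, which gives the formula in (c). The last claim follows since the $p$-th powers of an $\Fp$-basis of $A$ again form a basis.
\end{proof}

\begin{Rem}
By (c), a ring map $R\to\SW(A)$ induces a map $(R\otimes I)_\perf\to\SW(A)\otimes I$. We will obtain Theorem~\ref{thm:main} from a formula which recovers the source from all of these maps together:
\end{Rem}

\begin{Thm}\label{thm:perf}
For every commutative ring spectrum $R$, the canonical map
\begin{equation}\label{eq:gamma}
\gamma_R\colon(R\otimes I)_\perf\longrightarrow\lim_{R\to\SW(A)}\SW(A)\otimes I
\end{equation}
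is an equivalence. The limit is taken over the $\infty$-category of perfect rings $A$ equipped with a ring map $R\to\SW(A)$.
\end{Thm}

\begin{Rem}
The shape of \eqref{eq:gamma} is borrowed from the description of perfectoidization in \cite[Section 8]{BSprisms}. The proof has three parts. We first use affine stacks to reduce to free algebras; the idea of extending $\SW$ to perfect derived rings is due to Antieau \cite{Antieau}. We then compute the Goodwillie derivatives of the source by means of the Segal conjecture. This is the main step, Proposition~\ref{prop:key}. It is close in spirit to Yuan's theorem that the partial $K$-theory of $\Fp$, which governs iterated Frobenius maps, is $p$-adically discrete \cite{Yuan}; compare also the coalgebraic Frobenius of \cite{Nikolaus}. Finally, a theorem of Breen gives the same derivatives for the target.
\end{Rem}

\begin{Prop}\label{prop:sifted}
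The limit in \eqref{eq:gamma} exists, its homotopy groups are $p$-power torsion, and it preserves sifted colimits as a functor of $R$.
\end{Prop}

\begin{proof}
We use the following facts about the $\infty$-category of derived (possibly nonconnective) commutative $\Fp$-algebras. It is presentable, the forgetful functor to spectra preserves limits and sifted colimits, and the connective objects are the animated rings \cite[Section 4]{Raksit}. It carries a natural Frobenius endomorphism extending the usual one \cite[Section 2.4]{Holeman}. Every coconnective object $B$ is the totalization of a cosimplicial ordinary algebra $A^\bullet$. If $A^\bullet$ is chosen cofibrant, then
\begin{equation}\label{eq:res}
|\Hom(A^\bullet,A)|\xrightarrow{\ \sim\ }\Map(B,A)
\end{equation}
for every ordinary algebra $A$; see \cite[Section 2.2]{Toen} and, for the comparison with derived rings, \cite{MM}.

Let $\cat D$ be the full subcategory on which Frobenius is invertible. It is presentable and closed under limits and colimits. A class in a positive homotopy group comes from a free animated ring and so is killed by Frobenius \cite[Proposition 11.6]{BSwitt}. Hence every $B\in\cat D$ is coconnective. Replacing $A^\bullet$ by its termwise colimit perfection, we obtain a cosimplicial perfect ring with $B\simeq\Tot A^\bullet$ which satisfies \eqref{eq:res} for all perfect~$A$. Consequently, any functor $G$ from perfect rings to a complete $\infty$-category has a right Kan extension to $\cat D$, given by
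\[
\widehat G(B)=\lim_{B\to A}G(A)\simeq\Tot G(A^\bullet).
\]

Put $G_T=\SW(-)\otimes T$. Then $\widehat G_{\Fp}(B)\simeq B$. By induction on the order of $\pi_*T$, the functor $\widehat G_T$ preserves limits and sifted colimits for every $p$-finite $T$. The spectra $T_s=\tau_{\le s}(\bS/p^s)$ are $p$-finite and $\SW\simeq\lim_sG_{T_s}$. It follows that $\widehat{\SW}\colon\cat D\to\CAlg(\Sp)$ preserves limits and $\omega_1$-filtered colimits, so it has a left adjoint $R\mapsto B_R$. Maps $B_R\to A$ are the same as maps $R\to\SW(A)$, and the limit in \eqref{eq:gamma} is therefore $\widehat G_I(B_R)$.

Finally, $I\simeq\colim_sIT_s$ is a filtered colimit of coconnective $p$-finite spectra. Filtered colimits commute with totalizations of coconnective spectra, so $\widehat G_I\simeq\colim_s\widehat G_{IT_s}$. This functor preserves sifted colimits and has $p$-power torsion homotopy groups.
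\end{proof}

\begin{Cons}
Let $j,N\ge1$ and let $R_N=\Sym((S^{-N})^{\oplus j})$ be the free commutative ring spectrum on $j$ classes of degree $-N$. It is the sum of its multihomogeneous parts $R_{N,d}$. For a tuple $d=(d_1,\dots,d_j)$ of positive integers, let $\Sigma_d=\prod_i\Sigma_{d_i}$ and let $U=U_d$ be the sum of the reduced real permutation representations of the factors. Then
\[
DR_{N,d}\simeq\Sigma^{Nj}(S^{NU}\otimes\bS_p)^{h\Sigma_d},\quad\text{and we put}\quad T(d)=\colim_N\,(S^{NU}\otimes\bS_p)^{h\Sigma_d}.
\]
The inclusion $S^0\to S^{NU}$ induces $\bS_p\to T(d)$. We call the homotopy classes in its image \emph{constant}.

Let $L$ be a finite $p$-group acting on sets $X_i$ of cardinality $d_i$. The Segal conjecture \cite{Carlsson} and the tom Dieck splitting \cite[Section V.11]{LMS} give
\begin{equation}\label{eq:tD}
\pi_m(S^{NU}\otimes\bS_p)^{hL}\cong\bZ_p\otimes\pi_m^L(S^{NU})\cong\bigoplus_{(K)}\bZ_p\otimes\pi_m\big((S^{NU^K})_{hN_L(K)/K}\big),
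\end{equation}
where $K$ runs through the conjugacy classes of subgroups of $L$. For $N>m$ only those $K$ with $U^K=0$ contribute, that is, those which are transitive on every $X_i$. If $L$ is a Sylow subgroup of $\Sigma_d$, then restriction to $L$ is split injective, compatibly in~$N$. Indeed, its composite with the transfer is multiplication by a class in $\pi_0\bS_p^{h\Sigma_d}$ of augmentation $[\Sigma_d:L]$, which is a unit. We conclude that $T(d)$ is connective, that $\pi_mT(d)$ is attained at every stage $N>m$, and that $T(d)=0$ unless each $d_i$ is a power of~$p$.

The Frobenius of $R_N$ maps $R_{N,d}$ into $(R_{N,pd})^{tC_p}$. Hence $\varphi$ multiplies multidegrees by $p$, and its dual gives maps $\kappa\colon\pi_mT(pd)\to\pi_mT(d)$.
\end{Cons}

\begin{Lem}\label{lem:kappa}
Let $L$ act on the sets $X_i$ as above and let $L\times C_p$ act on the sets $X_i\times C_p$. For $x\in\pi_mT(pd)$ we have $(\kappa x)|_L=\Phi^{C_p}(x|_{L\times C_p})$, where $\Phi$ denotes geometric fixed points. In particular, $\kappa$ sends each constant class to the same constant class.
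\end{Lem}

\begin{proof}
Let $V=N(\mathbb R^j\oplus U_d)$. The class $x|_{L\times C_p}$ is a Borel equivariant map $g$ from a shift of $(S^{-V})^{\otimes p}=S^{-V\otimes\mathbb R[C_p]}$ to $\bS_p$. By Lemma~\ref{lem:phi}(b), $(\kappa x)|_L$ is the composite of the Tate diagonal of $S^{-V}$ with $\can^{-1}\circ g^{tC_p}$. This formula is $\bZ_p$-linear in $g$, so by \eqref{eq:tD} it suffices to compare it with $\Phi^{C_p}g$ when $g$ is a map of genuine $(L\times C_p)$-spectra with target $\bS$.

The natural transformation $\Phi^{C_p}\to(-)^{tC_p}$ is $\can$ on $\bS$. On $(S^V)^{\otimes p}$ it is induced by the diagonal of the $L$-space $S^V$, so it is $L$-equivariantly the Tate diagonal. Both transformations are lax monoidal, so the same holds for the inverse sphere $S^{-V}$. Now use naturality in $g$.
\end{proof}

\begin{Prop}\label{prop:key}
For $n\in\bZ^j$ write $p^{n+r}=(p^{n_1+r},\dots,p^{n_j+r})$. For every $m$, the inclusion of the constant classes is an isomorphism
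\[
\pi_m\bS_p\xrightarrow{\ \sim\ }\lim_r\pi_mT(p^{n+r}),
\]
where the limit is taken along $\kappa$ over all $r\ge-\min_in_i$.
\end{Prop}

\begin{Rem}
Each group in this tower has contributions from many transitive $p$-subgroups, and we must show that only one copy of $\pi_m\bS_p$ survives. As in Quillen's proof that $GL_\infty(\Fp)$ has trivial mod $p$ homology, the mechanism is that a class becomes trivial when it extends over too many symmetries. We fix $m$ and write $\Pi(Q)=\bZ_p\otimes\pi_m^Q(\bS)$ for a finite $p$-group $Q$. For $V=\Fp^s$, let
\[
H_s=(\Fp\oplus V)\rtimes V^*,\qquad\psi\cdot(t,v)=(t+\psi(v),v),
\]
be the Heisenberg group, with center $Z=\Fp$.
\end{Rem}

\begin{Lem}\label{lem:heis}
Let $Q$ be a finite $p$-group. If $y\in\Pi(Z\times Q)$ is restricted from $H_s\times Q$ for every $s$, then $y$ is inflated from $Q$.
\end{Lem}

\begin{proof}
Put $G_0=Z\times Q$ and $|Q|=p^q$. Fix $s$, put $G=H_s\times Q$, and let $y_s\in\Pi(G)$ restrict to $y$. Subtracting the inflations of $\Phi^Zy$ and $\Phi^Zy_s$, we may assume that both vanish, and we must show that $y=0$. By the tom Dieck splitting, $y_s$ is a sum of classes $y_J$, where $J\le G$ does not contain $Z$ and $y_J$ comes from the universal space for the family of subgroups subconjugate to $J$.

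The group $J\cap H_s$ meets $Z$ trivially. It therefore embeds in $H_s/Z=V\oplus V^*$ as an isotropic subspace for the commutator pairing, so it has order at most $p^s$. Hence the image $\bar J$ of $J$ in $G/G_0=V\oplus V^*$ has dimension at most $s+q$. One of the two subgroups $V,V^*$ of $H_s$ thus contains a subspace $C$ of dimension at least $(s-q)/2$ with $C\cap\bar J=0$.

All conjugates of $J$ have image $\bar J$, so a subgroup of $G_0\times C$ which is subconjugate to $J$ lies in $G_0$. The restriction of $y_J$ to $G_0\times C$ therefore comes from
\[
(\Sigma^\infty_+EC)^{G_0\times C}\simeq\bS^{G_0}\otimes\Sigma^\infty_+BC,
\]
where superscripts denote genuine fixed points. On this spectrum, restriction to $G_0$ is induced by the transfer $\Sigma^\infty_+BC\to\bS$. That map is a tensor product of $\dim C$ copies of the transfer $\Sigma^\infty_+BC_p\to\bS$, which is zero on mod $p$ homology. So $y_J|_{G_0}$ has Adams filtration at least $(s-q)/2$ in $\bZ_p\otimes\pi_m(\bS^{G_0})$, and the same is true of $y$. Since $s$ is arbitrary and $\bS^{G_0}$ is connective of finite type, $y=0$.
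\end{proof}

\begin{Cons}
Fix an element $(x_r)$ of the limit in Proposition~\ref{prop:key}. A \emph{configuration} $(L,K,X)$ consists of a finite $p$-group $L$, a normal subgroup $K$, and a disjoint union $X=X_1\sqcup\dots\sqcup X_j$ of $L$-sets such that $K$ is transitive on each $X_i$ and $(|X_1|,\dots,|X_j|)=p^{n+r}$ for some $r$. The action need not be faithful. Since $U^K=0$, we obtain a class
\[
\theta(L,K,X)=\Phi^K(x_r|_L)\in\Pi(L/K),
\]
which depends only on the isomorphism classes of the $L$-sets $X_i$. These classes satisfy:
\begin{enumerate}[label=(\roman*)]
\item if $h\colon L'\to L$ is a homomorphism and $K'\trianglelefteq L'$ has $h(K')=K$, then $\theta(L',K',h^*X)$ is the pullback of $\theta(L,K,X)$ along $L'/K'\to L/K$;
\item if $K\le K_1\trianglelefteq L$, then $\theta(L,K_1,X)=\Phi^{K_1/K}\theta(L,K,X)$;
\item $\theta(L\times C_p,K\times C_p,X\times C_p)=\theta(L,K,X)$.
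\end{enumerate}
The first two hold because $\Phi^K$ is computed by taking the $K$-fixed points of a map between representation spheres. The third is Lemma~\ref{lem:kappa}.
\end{Cons}

\begin{Lem}\label{lem:torsor}
Let $(L,K,X)$ be a configuration and $\tilde X\to X$ an $L$-equivariant $\Fp$-torsor. Let $M\subseteq\Fp^X$ be an $L$-submodule containing the constant functions, acting on $\tilde X$ by fiberwise translation. Then
\[
\theta(M\rtimes L,M\rtimes K,\tilde X)=\theta(L,K,X)\quad\text{in }\Pi(L/K).
\]
\end{Lem}

\begin{proof}
Put $Q=L/K$ and denote the left side by $\theta_M(\tilde X)$. We first show that
\begin{equation}\label{eq:ind}
\theta_M(\tilde X)=\theta_{\Fp}(\tilde X)
\end{equation}
by induction on $\dim M$, for all configurations and torsors at once. For the trivial torsor, the right side of \eqref{eq:ind} is $\theta(L,K,X)$ by (iii).

If $M\ne\Fp$, choose a submodule $\Fp\subseteq M'\subset M$ such that $Z=M/M'$ is one-dimensional. The $p$-group $L$ acts trivially on $Z$, so we may form
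\[
y=\theta(M\rtimes L,M'\rtimes K,\tilde X)\in\Pi(Z\times Q).
\]
By (i) and (ii), $y|_Q=\theta_{M'}(\tilde X)$ and $\Phi^Zy=\theta_M(\tilde X)$. It thus suffices to show that $y$ is inflated from $Q$.

Regard $M'$ as a module of functions on $\tilde X$ by pullback. Apply the induction hypothesis to the configuration defining $y$, the module $M'$ and the trivial torsor $\tilde X\times\Fp$. Doing this $s$ times gives, with $V=\Fp^s$ and $V^+=\Fp\oplus V$,
\[
y=\theta\big((M\oplus(M'\otimes V))\rtimes L,\ (M'\otimes V^+)\rtimes K,\ \tilde X\times V\big).
\]
The set $\tilde X\times V$ is a $V^+$-torsor over $X$, so all of $M\otimes V^+$ acts on it. The group $V^*$ acts on it too, by $\psi\cdot(\tilde x,v)=(\tilde x+\psi(v),v)$. This action commutes with $L$ and normalizes $M\otimes V^+$ and $M'\otimes V^+$, through its action on $V^+$. We obtain a configuration
\[
\big((M\otimes V^+)\rtimes(L\times V^*),\ (M'\otimes V^+)\rtimes K,\ \tilde X\times V\big)
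\]
whose quotient group is $H_s\times Q$, with $Z$ as the center of $H_s$. By (i), its class restricts to $y$. Lemma~\ref{lem:heis} now shows that $y$ is inflated, which proves \eqref{eq:ind}.

It remains to compare $\tilde X$ with the trivial torsor, and by \eqref{eq:ind} we may do so for $M=\Fp^X$. Choose a section to identify the set $\tilde X$ with $X\times\Fp$. Then $l\in L$ acts by $(x,t)\mapsto(lx,t+c_l(lx))$ for a $1$-cocycle $c\colon L\to M$. The automorphism $(f,l)\mapsto(f+c_l,l)$ of $M\rtimes L$ preserves $M\rtimes K$, induces the identity on $Q$, and pulls the trivial torsor back to $\tilde X$. So $\theta_M(\tilde X)=\theta_M(X\times\Fp)=\theta(L,K,X)$ by (i).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We claim that every class $\theta(L,K,X)$ is inflated from the trivial group. We prove this for configurations written in the form
\[
(\hat L,\hat K,\hat X)=\Big(L\times E,\ K\times E,\ \bigsqcup_iX_i\times E_i\Big),
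\]
where $K$ is transitive on each of the $L$-sets $X_i$, each $E_i$ is an elementary abelian $p$-group, and $E=\prod_iE_i$ acts by translation. Every configuration has this form with $E=0$. We use induction on $\sum_i|X_i|$. If every $X_i$ is a point, apply (i) to the projection $L\times E\to E$.

Otherwise, we may assume by (i) that $L$ acts faithfully on $\bigsqcup_iX_i$. The normal subgroup $K$ is nontrivial, so it contains an element $c$ of order $p$ which is central in~$L$. This element acts freely or trivially on each $X_i$, and freely on at least one. Apply Lemma~\ref{lem:torsor} to the trivial torsor over $\hat X$ and the module of functions which are constant on each orbit. This replaces every $E_i$ by $E_i\oplus\Fp$ without changing the class, so we may assume that all $E_i$ are nonzero. Choose $e\in E$ such that $e_i\ne0$ exactly when $c$ acts trivially on $X_i$. Then $z=(c,e)\in\hat K$ is central in $\hat L$, has order $p$, and acts freely on~$\hat X$. Thus $\hat X\to\hat X/z$ is an equivariant $\Fp$-torsor, and
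\[
\theta(\hat L,\hat K,\hat X)=\theta(\Fp\times\hat L,\Fp\times\hat K,\hat X)=\theta(\hat L,\hat K,\hat X/z).
\]
The first equality is (i) for the homomorphism $(t,l)\mapsto z^tl$ and the second is Lemma~\ref{lem:torsor}. Now $\hat X/z=\bigsqcup_i(X_i/c)\times(E_i/e_i)$. By (i) we may replace $E$ by $\prod_iE_i/e_i$, and the claim follows from the induction hypothesis.

Next fix $r$ and let $L$ be a Sylow subgroup of $\Sigma_d$, where $d=p^{n+r}$, with its tautological set $X$. Call $K\le L$ transitive if it is transitive on each $X_i$; the group $L$ itself is transitive. For such $K$, the claim and (i) show that $\theta(N_L(K),K,X)$ is the inflation of $\theta_K:=\theta(K,K,X)\in\pi_m\bS_p$. By (ii), $\theta_K=\theta_{N_L(K)}$. Normalizers grow in a $p$-group, so $\theta_K=\theta_L$ for all transitive $K$.

Let $x'$ be the difference between $x_r$ and the constant class $\theta_L$. We have shown that $\Phi^K(x'|_{N_L(K)})=0$ for all transitive $K$. If $x'\neq0$, choose $K$ maximal among the subgroups at which $x'|_L$ has a nonzero component in \eqref{eq:tD}. Then $\Phi^K(x'|_{N_L(K)})$ is the image of that component under the inclusion of the free summand of $\Pi(N_L(K)/K)$, so it is nonzero. This contradiction shows that $x_r$ is constant. Since $\Phi^L$ is a left inverse to the inclusion of the constants and $\kappa$ preserves constants, the proposition follows.
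\end{proof}

\begin{Lem}\label{lem:breen}
For $n\in\bZ^j$, let $\mu_n\colon\SW^{\otimes j}\to\SW$ be the natural transformation which applies the $n_i$-th power of the Witt vector Frobenius to the $i$-th factor and then multiplies. These transformations induce an equivalence
\[
\bigoplus_{n\in\bZ^j}I\xrightarrow{\ \sim\ }\Nat(\SW^{\otimes j},\SW\otimes I).
\]
\end{Lem}

\begin{proof}
Consider the same map with a spectrum $T$ in place of $I$. For $T=\Fp$ the target is $\RHom(\Ga^{\otimes j},\Ga)$, computed in functors from perfect rings to $\Fp$-vector spaces, where $\Ga(A)=A$. The functor $\Ga$ has a resolution by finite sums of the projective functors $\Fp[\Ga^s]$, by \cite[Proposition 10.1]{FLS}. Maps $\Fp[\Ga^s]\to\Ga$ are functions on perfect affine $s$-space. As this space has no higher coherent cohomology, the same complex computes Ext groups of sheaves of $\Fp$-vector spaces on the perfect site. Breen's theorem \cite[Th\'eor\`eme 0.1]{Breen} therefore says that $\RHom(\Ga,\Ga)$ is concentrated in degree zero, with basis the maps $a\mapsto a^{p^n}$ for $n\in\bZ$. Taking the $j$-th tensor power of the resolution gives $\RHom(\Ga^{\otimes j},\Ga)\simeq\RHom(\Ga,\Ga)^{\otimes j}$.

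This proves the claim for $T=\Fp$ and hence for all $p$-finite $T$. It also holds for the fiber of $p\colon I\to I$. Indeed, this spectrum is coconnective with finite homotopy groups, and in any given degree both sides depend only on finitely many of those groups.

It remains to see that the target for $T=I$ has $p$-power torsion homotopy groups. The counit
\begin{equation}\label{eq:counit}
(\Sigma^\infty\Omega^\infty\Sigma^N\SW)^{\otimes j}\to\Sigma^{Nj}\SW^{\otimes j}
\end{equation}
has $N(j+1)$-connective fiber, and its source is a summand of $\Sigma^\infty_+\Map(R_N,\SW(-))$. So each homotopy group in question is a summand of a homotopy group of the target of $\gamma_{R_N}$ for large $N$, and Proposition~\ref{prop:sifted} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perf}]
Both sides of \eqref{eq:gamma} preserve sifted colimits, the target by Proposition~\ref{prop:sifted}. Every commutative ring spectrum is a geometric realization of free ones, and these are filtered colimits of free algebras on finite spectra. Moreover, $\Sym(\Sigma X)$ is the realization of the bar construction with terms $\Sym(X^{\oplus s})$. It therefore suffices to treat $R=\Sym(Y^\vee)$, where $Y^\vee$ is the Spanier--Whitehead dual of a $1$-connective finite spectrum $Y$. Both sides have $p$-power torsion homotopy groups, so we may pass to Brown--Comenetz duals.

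For a functor $G$ from perfect rings to spectra, put $G^\sharp=I\Nat(G,\SW\otimes I)$. This construction is exact. It preserves $m$-connectivity because $\SW\otimes I$ is coconnective. The dual of $\gamma_R$ is a map $\mathsf M(Y)\to\mathsf F(Y)$, natural in the finite spectrum $Y$, where
\[
\mathsf M(Y)=\big(\Sigma^\infty_+\Omega^\infty(Y\otimes\SW)\big)^\sharp\quad\text{and}\quad\mathsf F(Y)=\lim_\kappa\prod_{e\ge0}(Y^{\otimes e}\otimes\bS_p)^{h\Sigma_e}.
\]

Call a functor $F$ from finite spectra to spectra \emph{convergent} if for every $j\ge0$ it maps to a $j$-excisive functor with fiber that is $((j+1)m-1)$-connective on $m$-connective spectra, for all $m\geq1$. That functor is then the $j$-excisive approximation $P_jF$; see \cite[Proposition 1.6]{Goodwillie}. It follows that the Taylor tower of $F$ converges on $1$-connective spectra, and that the derivatives are given by cross effects:
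\begin{equation}\label{eq:der}
\pi_m\partial_jF\cong\pi_{m+Nj}\cre_jF(S^N,\dots,S^N)\quad\text{for }N\gg m.
\end{equation}

The functor $\mathsf M$ is convergent because the fiber of $\Sigma^\infty_+\Omega^\infty\to P_j(\Sigma^\infty_+\Omega^\infty)$ is $(j+1)m$-connective on $m$-connective spectra for $m\ge1$; see \cite{AK}. The $e$-th factor of the product in $\mathsf F$ is $e$-excisive. For $j\ge1$, its $j$-th derivative is the sum of the connective spectra $T(d)$ with $d_1+\dots+d_j=e$. So this factor satisfies the same estimate as $\Sigma^\infty_+\Omega^\infty$, uniformly in $e$. Products preserve connectivity and sequential limits lower it by at most one, so $\mathsf F$ is convergent as well. For $Y=0$ the map is an equivalence by Lemma~\ref{lem:phi}(a), since $\Fp$ is the initial perfect ring. It remains to show that $\partial_j\mathsf M\to\partial_j\mathsf F$ is an equivalence for $j\ge1$.

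By \eqref{eq:counit} and Lemma~\ref{lem:breen}, we have $\partial_j\mathsf M\simeq(\SW^{\otimes j})^\sharp\simeq\prod_{\bZ^j}\bS_p$. The cross effect \eqref{eq:der} of $\mathsf F$ is the Brown--Comenetz dual of $\colim_\varphi\bigoplus_dR_{N,d}\otimes I$, with $d$ ranging over tuples of positive integers. Hence
\[
\pi_m\partial_j\mathsf F\cong\prod_{n\in\bZ^j}\lim_r\pi_mT(p^{n+r})\cong\prod_{n\in\bZ^j}\pi_m\bS_p
\]
by Proposition~\ref{prop:key}. Both derivatives thus satisfy $\pi_*\cong\pi_0\otimes\pi_*\bS$, and it suffices to check the map on $\pi_0$. There it is dual to the map
\begin{equation}\label{eq:pi0}
\bigoplus_{n\in\bZ^j}\colim_r\pi_{-Nj}(R_{N,p^{n+r}}\otimes I)\longrightarrow\pi_0\Nat(\SW^{\otimes j},\SW\otimes I)
\end{equation}
induced by $\gamma_{R_N}$ for large $N$. By Proposition~\ref{prop:key}, pairing with the constant class $1$ identifies each summand of the source with $\bQ_p/\bZ_p$. An element of the target is determined by the natural map $W(A)^{\otimes j}\to W(A)\otimes\bQ_p/\bZ_p$ that it induces on $\pi_0$.

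Let $d=p^{n+r}$ and let $y\in\pi_{-Nj}(R_{N,d}\otimes I)$ correspond to $u\in\bQ_p/\bZ_p$. Elements $a_1,\dots,a_j\in A$ give maps $[a_i]\colon S^N\to\Omega^\infty\Sigma^N\SW(A)$, hence a family of ring maps $R_N\to\SW(A)$ parametrized by $(S^N)^{j}$. On the summand $R_{N,d}$, this family factors through the top cell $S^{Nj}$ and is the $\Sigma_d$-equivariant composite
\[
S^{Nj}\otimes\bigotimes_i(S^{-N})^{\otimes d_i}\xrightarrow{\ \mathrm{diag}\ }\bigotimes_i(S^N\otimes S^{-N})^{\otimes d_i}\simeq\bS\longrightarrow\SW(A).
\]
The first map is the constant class $1$. The second is the product of the total $d_i$-th power operations on the $[a_i]$. Since $[a_i]$ is the image of $t\in\bS[t]$, it is simply $\prod_i[a_i]^{d_i}$ with trivial equivariance. To obtain $\gamma$ on the $r$-th term of the colimit we must still apply $\varphi_{\SW(A)}^{-r}$. By Lemma~\ref{lem:phi}(c), the image of $y$ under \eqref{eq:pi0} therefore sends
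\[
[a_1]\otimes\dots\otimes[a_j]\longmapsto\Big[\prod_ia_i^{p^{n_i}}\Big]\otimes u,
\]
up to a sign fixed by the choice of orientations. This map is killed by a power of $p$, and Teichm\"uller representatives generate $W(A)$ modulo any such power. So it equals $\pm\mu_n\otimes u$, and \eqref{eq:pi0} is an isomorphism by Lemma~\ref{lem:breen}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
$(d)\Rightarrow(c)$: Extending $1$ to an $\Fp$-basis of $k$ shows that the unit $\bS_p\to\SW(k)$ has a retraction.

$(c)\Rightarrow(b)$: For a $p$-local spectrum $X$, the injection $\pi_*X\to\bZ_p\otimes\pi_*X=\pi_*(\bS_p\otimes X)$ factors through $\pi_*(R\otimes X)$.

$(b)\Rightarrow(a)$: The spectrum $I$ is $p$-local and nonzero.

$(a)\Rightarrow(d)$: Suppose that $R$ has no spherical point. Every nonzero perfect ring maps to an algebraically closed field, so only $A=0$ occurs in \eqref{eq:gamma}. By Theorem~\ref{thm:perf}, $(R\otimes I)_\perf=0$. The map $\eta\colon I\to R\otimes I$ induced by the unit satisfies $\varphi_R\circ\eta\simeq\eta$ by Lemma~\ref{lem:phi}(a). So every class in the image of
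\[
\pi_*(R\otimes\eta)\colon\pi_*(R\otimes I)\to\pi_*(R\otimes R\otimes I)
\]
is fixed by $R\otimes\varphi_R$. It is also killed by a power of $R\otimes\varphi_R$, since $R\otimes(R\otimes I)_\perf=0$. Thus $\pi_*(R\otimes\eta)=0$. But the multiplication of $R$ splits this map, so $R\otimes I=0$.
\end{proof}

\begin{Rem}
We now return to families of functors. A $p$-local, rigidly-compactly generated, symmetric monoidal stable $\infty$-category $\cat S$ receives a unique geometric functor $f^*\colon\Sp_{(p)}\to\cat S$, that is, a unique colimit-preserving symmetric monoidal functor. For such functors, a single object tests joint conservativity, and a single functor is always responsible for it:
\end{Rem}

\begin{Cor}\label{cor:families}
Let $\{f_i^*\colon\Sp_{(p)}\to\cat S_i\}$ be a family of such functors and let $R_i$ be the endomorphism ring spectrum of the unit of $\cat S_i$. The following are equivalent:
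\begin{enumerate}
\item the family is jointly conservative;
\item $f_i^*(I)\ne0$ for some $i$;
\item some $R_i$ has a spherical point;
\item some $f_i^*$ is faithful on the homotopy category of finite $p$-local spectra.
\end{enumerate}
Moreover, every conservative commutative algebra in $\Sp_{(p)}$ is descendable.
\end{Cor}

\begin{proof}
The projection formula gives $f_{i*}f_i^*X\simeq R_i\otimes X$. By adjunction, $f_i^*X=0$ if and only if this spectrum vanishes. So $(a)\Rightarrow(b)\Rightarrow(c)$ by Theorem~\ref{thm:main}. By duality and passage to filtered colimits, $f_i^*$ is faithful on finite spectra if and only if $\pi_*X\to\pi_*(R_i\otimes X)$ is injective for every $p$-local $X$. This condition implies (a), and we saw in the proof of Theorem~\ref{thm:main} that it follows from (c).

If $R$ is conservative, the same injectivity says that the fiber $F\to\bS_{(p)}$ of its unit is a phantom map. A composite of two phantom maps of spectra is null \cite{CS}, so $F\otimes F\to\bS_{(p)}$ is null and $R$ is descendable \cite[Proposition 3.27]{Mathew}.
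\end{proof}

\begin{Rem}
The enhancement cannot be dropped. Take an $\mathbb E_4$-ring $\bS/p^s$ as in Remark~\ref{rem:En}, so that its modules form a tt-category. Base change to $\bS/p^s$ and to $\bQ$ is then a jointly conservative pair of tt-functors, neither of which is conservative.
\end{Rem}

\begin{Rem}
Over an arbitrary base, Theorem~\ref{thm:main} gives the counterpart of \cite[Theorem 1.9]{BCHS} for spherical points:
\end{Rem}

\begin{Cor}
For a family $\{R\to R_i\}$ of maps of commutative ring spectra, the following are equivalent:
\begin{enumerate}
\item for every spherical point $R\to\SW(k)$ there is an extension $k\subseteq k'$ of algebraically closed fields such that $R\to\SW(k')$ factors through some $R_i$;
\item for every commutative $R$-algebra $C$ with $C\otimes I\ne0$, we have $R_i\otimes_RC\otimes I\ne0$ for some $i$.
\end{enumerate}
In particular, \textup{(a)} holds if the functors $\Mod(R)\to\Mod(R_i)$ are jointly conservative.
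\end{Cor}

\begin{proof}
Assume (a). By Theorem~\ref{thm:main}, $C$ has a spherical point. After enlarging the field, its restriction to $R$ factors through some $R_i$. This gives a spherical point of $R_i\otimes_RC$, and (b) follows. Conversely, (b) with $C=\SW(k)$ and Theorem~\ref{thm:main} provide a ring map $R_i\otimes_R\SW(k)\to\SW(k')$. Its restriction to $\SW(k)$ is induced by a field extension because $\SW$ is fully faithful.
\end{proof}

\begin{Exa}
Suppose that some nonzero element of $\pi_*\bS_{(p)}$ vanishes in $\pi_*R_{(p)}$. Then $R$ has no spherical point, so every map $R\to\Sigma^n\bS_p$ is null. For $R=\Fp$ and $R=MU$ this is the classical vanishing of stable cohomotopy due to Lin \cite{Lin} and Ravenel \cite{Ravenel}. It applies equally to the commutative ring spectrum obtained by attaching a single $\mathbb E_\infty$-cell to $\bS_{(p)}$ along an essential map, however large its Adams filtration.\qed
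\end{Exa}

\begin{Exa}
Let $\xi\colon X\to bgl_1(\bS_p)$ be a map of connective spectra such that $\Omega^\infty\xi$ is null as a map of spaces. Then the Thom spectrum $M\xi$ splits off $\bS_p$, so it has a spherical point $M\xi\to\SW(k)$. Such a ring map is the same as a nullhomotopy of the composite $X\to bgl_1(\SW(k))$; see \cite{ABGHR}. Thus an infinite loop map to $BGL_1(\bS_p)$ which is null as a map of spaces becomes null as an infinite loop map after extending the residue field.\qed
\end{Exa}

\end{document}
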